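# THE WEAK PINSKER PROPERTY: LOCALLY COMPACT GROUPS, A CONVERSE, AND AN OPTIMAL EXPONENT

Claude

*Autonomous unpublished manuscript*

**Abstract.** Austin proved the weak Pinsker property for free ergodic actions of countable amenable groups. We extend his theorem, in its relative form, to noncompact unimodular amenable locally compact groups of zero self-entropy. These include $\mathbb R^d$ and all noncompact nilpotent Lie groups.

Neither the self-entropy hypothesis nor amenability can simply be dropped. The property fails for a certain unimodular metabelian group, and for every non-amenable countable sofic group. Among infinite sofic groups it therefore characterizes amenability.

We also find the optimal exponent in the decomposition theorem behind Austin's proof, and remove that theorem's dependence on the alphabet.

## 1 Introduction

### *The weak Pinsker property*

All groups are locally compact and second countable. A **$G$-system** is a measure-preserving Borel action of $G$ on a standard probability space. Following Thouvenot [Th77], a system has the **weak Pinsker property** if it is the direct product of a Bernoulli system and a system whose entropy is as small as one likes.

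Austin [Au18] established this for free ergodic actions of countable amenable groups. A theorem of Fieldsteel [Fi84] then gives it for flows. In [Au18, §16.3] Austin asks whether these results are cases of one theorem about locally compact groups. I know of no previous answer, even for $\mathbb R^2$.

Let $G$ be noncompact, unimodular and amenable, with Haar measure $|\cdot|$. Let $\Pi$ be the unit-intensity Poisson process on $G\times[0,\infty)$, with $G$ translating the first coordinate. This system is free and mixing. Call a system **Bernoulli** if it is trivial or is a free factor of $\Pi$. For countable $G$ this gives the Bernoulli shifts [OW87], and for $\mathbb R$ it gives the Bernoulli flows.

For $V,F\subseteq G$ put $V_F:=\bigcap_{f\in F}f^{-1}Vf$. Our hypothesis is:

> **(Z)** For every compact identity neighbourhood $V$ and every $\delta>0$, there are compact sets $F$ of arbitrarily large measure with $|V_F|\ge e^{-\delta|F|}$.

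This follows by pigeonholing from the condition of *zero self-entropy* of Ornstein and Weiss [OW87] (see [Av10, §3.1]). It is immediate for discrete groups and abelian groups. It also holds for compactly generated Lie groups of superlinear growth, because $-\log|V_F|=O(R)$ when $F$ is a word ball of radius $R$.

**Theorem A.** *Let $G$ be a noncompact unimodular amenable group satisfying* (Z). *Let $X$ be a free ergodic $G$-system, $Y$ a factor of $X$, and $\varepsilon>0$. Then $X$ has a free factor $W$ with $h(W)<\varepsilon$ and a Bernoulli factor $B$ which give a splitting*
$$X\cong (Y\vee W)\times B.$$

The entropy $h$ is defined in Section 2. For countable $G$ this is [Au18, Theorem 15.1], and taking $Y$ trivial gives the weak Pinsker property. The proof uses Austin's theorem for a single automorphism, applied on a cross-section. Transfers of this kind come from [RW00, DP02, Av10]. The main new step is the construction of a cross-section that carries little entropy, even though its points have continuously varying positions.

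### *The limits of the property*

One would like to remove the hypotheses on $G$. This is impossible.

**Theorem B.**

1. *There is a unimodular metabelian group with a free ergodic system of positive entropy that has no nontrivial Bernoulli factor.*
2. *Every non-amenable countable sofic group has a free mixing system $X$ of positive Rokhlin entropy with the following property. If $X\cong Y\times B$ and $B$ is a factor of a Bernoulli shift, then $B$ is trivial.*

Rokhlin entropy is the infimum of the Shannon entropies of generating partitions. For free ergodic actions of countable amenable groups it is the usual entropy [ST16], so we obtain:

**Corollary.** *A countably infinite sofic group is amenable if and only if all its free ergodic systems have the weak Pinsker property with respect to Rokhlin entropy.*

Counterexamples were previously found for free groups of large rank by Bowen [Bo22], and for certain free products of finite cyclic groups by Austin, Bowen and Shriver [ABS]. The idea of using parity-check codes is from [ABS]. That paper also obtains completely positive entropy, which is not claimed here. Both papers use random sofic approximations, which are unavailable for a general group.

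### *Measure concentration*

Let $A$ be finite and let $\mu$ be a probability measure on $A^n$ with marginals $\mu_i$. Its **total correlation** is $\mathrm{TC}(\mu):=\sum_i\mathrm H(\mu_i)-\mathrm H(\mu)$. Write $\bar d$ for transportation distance in the normalized Hamming metric and $\mathrm D$ for Kullback–Leibler divergence. As in [Au18], $\mu$ satisfies $\mathrm T(\kappa,r)$ if
$$\bar d(\gamma,\mu)\le \mathrm D(\gamma\|\mu)/\kappa+r\quad\text{for all probability measures }\gamma.$$

**Theorem C.** *Let $\varepsilon,r\in(0,1)$ and $c>\dfrac{1-r}{\varepsilon r}$. There are $\kappa,K>0$ such that, for all $A$, $n$ and $\mu$, the set $A^n$ has a partition $V_1,\dots,V_m$ with*

- (a) $m\le Ke^{c\,\mathrm{TC}(\mu)}$,
- (b) $\mu(V_1)<\varepsilon$,
- (c) *$\mu(\,\cdot\,|V_j)$ satisfies $\mathrm T(\kappa n,r)$ for each $j\ge2$.*

*For $c<\dfrac{1-r}{\varepsilon r}$ this is false, even if arbitrary mixtures are allowed in place of partitions.*

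Theorems B and C of [Au18] give such decompositions with an unspecified $c$. The partition version there needs $n$ to be large in terms of $A$, and Austin asks whether this is necessary. Theorem C shows that it is not.

### *Outline of the rest of the paper*

Parts I, II and III prove Theorems A, B and C respectively. They are independent, apart from the definition of entropy. Section 9 lists what is left open.

# PART I. LOCALLY COMPACT AMENABLE GROUPS

## 2 Background on entropy and cross-sections

In this part $G$ is as in Theorem A. Fix a proper right-invariant metric on $G$, and let $U_r$ be the closed ball of radius $r$ about $e$. We write $F\to\infty$ for a Følner sequence of compact sets, meaning that $|KF|/|F|\to1$ for every nonempty compact $K$. Null invariant sets are discarded without comment.

### *2.1 Entropy*

For a finite-valued observable $\beta$ on $X$ and a finite $P\subset G$, let $\beta^P(x):=(\beta(gx))_{g\in P}$. Define
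$$h(X):=\sup_{\beta}\ \sup_{L<\infty}\ \limsup_{F\to\infty}\ \frac1{|F|}\sup\big\{\mathrm H(\beta^P):\ P\subseteq F,\ \#P\le L|F|\big\},\tag{1}$$
where all Følner sequences are allowed. This is Kolmogorov–Sinai entropy when $G$ is countable or is $\mathbb R$. In general it is the Shannon-entropy form of the name-counting definition of [OW87]: the values of $\beta$ on a fine net in $F$ determine its $F$-name up to a small mean error. Only (1) is used below.

### *2.2 Cross-sections*

Let $(X,\mu)$ be free and ergodic. A **cross-section** is a Borel set $C$ such that $GC$ is conull and the sets $C_x:=\{g:gx\in C\}$ are $\rho$-separated for some fixed $\rho>0$. We use the following facts [KPV15, Theorem 4.2 and Proposition 4.3].

Cross-sections exist. Each carries a finite measure $\mu_C$ such that
$$\int_X\sum_{g\in C_x}f(g,gx)\,d\mu(x)=\int_C\int_G f(g,c)\,dg\,d\mu_C(c)\qquad(f\ge0).\tag{2}$$
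Its **intensity** is $\iota(C):=\mu_C(C)$. The orbit relation restricted to $C$ preserves $\mu_C$, is ergodic and amenable, and has infinite classes. By [CFW81] and Dye's theorem, it is generated by an automorphism $T$ isomorphic to an odometer. Write $T^jc=\alpha_j(c)c$ with $\alpha_j(c)\in G$.

If $\pi:X'\to X$ is an ergodic extension, then $\pi^{-1}C$ is a cross-section of $X'$. The map $c\mapsto\alpha_1(\pi c)c$ generates its orbit relation, and we call this map the **lift** of $T$.

Suppose the lifts of $T$ to two extensions are isomorphic over $C$ by a map $\Phi$. Then
$$gc\mapsto g\Phi(c)\tag{3}$$
is an isomorphism of the two extensions over $X$. It is well defined because $\Phi$ commutes with the lifts, and it preserves measure by (2).

A **labelling** is a Borel map $\xi:C\to\mathbb N$. Its entropy $\mathrm H(\xi)$ is computed from the normalization of $\mu_C$. The **configuration** of $x$ is
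$$\omega_\xi(x):=\{(g,\xi(gx)):g\in C_x\}\subset G\times\mathbb N.$$
We have $\omega_\xi(gx)=\omega_\xi(x)g^{-1}$, so $\omega_\xi$ is a factor map. Call its image $X_\xi$.

### *2.3 Results about single automorphisms*

Let $T$ be ergodic and aperiodic, let $\mathcal F$ be an invariant $\sigma$-algebra, and let $\delta>0$. Besides Ornstein's isomorphism theorem for finite or infinite entropy, we need three results.

- **(I)** [Au18, Theorem A]. There is an invariant $\mathcal F'\supseteq\mathcal F$ with $h(T,\mathcal F'\,|\,\mathcal F)<\delta$ that has an independent complement on which $T$ is a Bernoulli shift, possibly trivial.
- **(II)** The relative generator theorem (see [Se19]). If $h(T\,|\,\mathcal F)<\delta$, then some countable-valued observable of Shannon entropy less than $\delta$ generates the system together with $\mathcal F$.
- **(III)** Thouvenot's factor theorem [Th75]. Let $T$ have finite entropy and let $S$ be a Bernoulli shift. Every finite-entropy factor of $T\times S$ containing $T$ is isomorphic over $T$ to $T\times S'$ for some Bernoulli shift $S'$.

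In (III), $S$ may have infinite entropy. That case follows by approximating a generator within finite-entropy factors of $S$, since relative finite determination passes to relative $\bar d$-limits [Th75].

## 3 Free factors of small entropy

**Proposition 3.1.** *For every free ergodic $X$ and every $\eta>0$ there is a cross-section $C$ such that*
$$h(X_\xi)\le\eta+\iota(C)\,\mathrm H(\xi)\quad\text{for every labelling }\xi.$$

We start from any cross-section and repeatedly move its points slightly. After the $n$th round they form translates of a small number of rigid patterns.

*Proof.* Take a cross-section $C_0$, and rescale the metric so that it is $30$-separated. Let $\iota$ be its intensity. Then $\iota|U_1|\le1$, and we may make $\iota$ as small as we wish by passing to a subset. Choose $b\ge2$ such that $b$ left translates of $U_1$ cover $U_2$.

We begin with two observations. First, in (Z) we may also require
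$$e\in F\quad\text{and}\quad|U_1F|\le b|F|.\tag{4}$$
To see this, apply (Z) to $V_{U_1}$ to get a set $F_0$. Translate $F_0$ on the right so that it contains $e$, which does not change the relevant measures. Then take $F=U_1F_0$.

Second, let $K\ni e$ and $F$ be compact, let $r\le1$, and put $O:=(U_r)_K$. Choose $N\subseteq F$ maximal such that the sets $Ou$, $u\in N$, are disjoint. This gives a Borel map $q:F\to N$ with
$$\#N\le|U_1F|/|O|,\qquad \operatorname{dist}(p\,q(g),\,pg)\le2r\quad(p\in K,\ g\in F).\tag{5}$$

*Step 1: clusters.* Put $r_n:=2^{-n}$ and $\theta_n:=2^{-n-2}$. At stage $n$ we have the following Borel data:

- a set $C_n\subseteq C_0$, divided into **clusters** of $m_n$ points, each within one orbit;
- a compact set $K_n\ni e$ and a finite family $\mathcal P_n$ of $m_n$-element subsets of $K_n$, called **patterns**;
- for each cluster, a **base point** $a$ in its orbit, a pattern $P$, and a bijection $y_n$ from the cluster onto $Pa$.

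At stage $0$ the clusters are singletons, $K_0=\{e\}$ and $y_0(c)=c$. Set
$$O_n:=(U_{r_n})_{K_n},\qquad s_n:=\frac{\iota}{m_n}\log\frac{4eb\,m_n}{\theta_n\,\iota\,|O_n|}>0 .$$
We arrange that:

1. $C_{n+1}$ is a union of stage-$n$ clusters and has at least $1-\theta_n$ times the measure of $C_n$;
2. $y_{n+1}(c)\in U_{2r_n}y_n(c)$;
3. $s_n\le2^{-n-1}\eta$ and $(\iota/m_n)\log\#\mathcal P_n\le s_0+\dots+s_{n-1}$.

By the first condition, each $C_n$ has measure at least $\iota/2$. By the second, no point moves further than $4$, so the positions stay $22$-separated. The third holds for $n=0$ when $\iota$ is small.

The following consequence of (2) is used twice. If a family of stage-$n$ clusters has union of measure $t$, then the expected number of its members with base point in $Fx$ is $t|F|/m_n$.

*Step 2: the recursion.* Take a large $F$ satisfying (4), and let
$$k:=\lfloor\theta_n\,\mu_{C_0}(C_n)\,|F|/m_n\rfloor\ \ge\ \theta_n\iota|F|/(4m_n).$$
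Call a set of $k$ clusters admissible if all their base points lie in $Fa'$ for some $a'\in X$. Choose a maximal disjoint Borel family of admissible sets [KM04, Lemma 7.3]. Since $F$ is compact, we can also choose $a'$ for each of them in a Borel way.

Merge each chosen set into one new cluster with base point $a'$, and discard the remaining clusters. By maximality, every $Fx$ contains the base points of fewer than $k$ discarded clusters. The counting formula in Step 1 now gives the first condition.

Apply (5) with $K=K_n$ and $r=r_n$. If an old cluster occupies $Pga'$ with $g\in F$, move it to $Pq(g)a'$. This gives the second condition, with $m_{n+1}=km_n$ and $K_{n+1}=K_nF$.

By separation, different old clusters within a new one give different pairs $(P,q(g))$. So each new pattern is determined by a $k$-element subset of $\mathcal P_n\times N$. Hence
$$\#\mathcal P_{n+1}\le\Big(\frac{e\,\#\mathcal P_n\,\#N}{k}\Big)^k,\qquad\text{where}\quad\frac{\#N}{k}\le\frac{4b\,m_n}{\theta_n\iota|O_n|}.$$
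This gives the required bound on $\#\mathcal P_{n+1}$.

Finally, $m_{n+1}\ge\theta_n\iota|F|/4$, and $O_{n+1}=V_F$ for the neighbourhood $V=(U_{r_{n+1}})_{K_n}$, which does not depend on $F$. By (Z) we can therefore choose $F$ to make $s_{n+1}$ as small as required.

*Step 3: describing the limit.* On $C_\infty:=\bigcap_nC_n$ the positions converge to points $y(c)\in U_{4r_n}y_n(c)$. The set $C_\infty$ has positive measure, so $C:=y(C_\infty)$ is a $22$-separated cross-section. For each $n$, the set $C_\infty$ is a union of stage-$n$ clusters, which we call surviving.

Fix a labelling $\xi$ of $C$ with finite entropy. Say that $Z\subset G\times\mathbb N$ **$\delta$-approximates** a configuration $\omega$ **on $K$** if:

- every point of $Z$ is within $\delta$ of an equally labelled point of $\omega$;
- every point of $\omega$ lying over $K$ is within $\delta$ of an equally labelled point of $Z$.

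We claim that, for any $\delta>0$ and as $F\to\infty$, there is a countable-valued random set $Z(x)$ that $\delta$-approximates $\omega_\xi(x)$ on $F$ and satisfies
$$\mathrm H(Z)\le\big(\eta+\iota(C)\mathrm H(\xi)+o(1)\big)|F|.\tag{6}$$

Choose $n$ with $6r_n\le\delta$, and put $F':=K_n^{-1}U_4F$. Apply (5) to $F'$, again with $K=K_n$ and $r=r_n$. Let $Q(x)\subseteq\mathcal P_n\times N$ consist of the pairs $(P,q(g))$ that arise from surviving stage-$n$ clusters with pattern $P$ and base point $gx\in F'x$.

A random subset of a set of at most $M$ elements, with expected size at most $t\le M$, has entropy at most $t\log(eM/t)$. For large $F$ we may take $M=b\,\#\mathcal P_n|F'|/|O_n|$ and $t=\iota|F'|/m_n$. The third condition of Step 1 then gives
$$\mathrm H(Q)\le(s_0+\dots+s_n)|F'|\le\eta|F'|.$$

Each point of the sets $Pq(g)$ lies within $6r_n$ of a unique point of $C_x$. Give it the label of that point, and let $Z(x)$ be the resulting labelled set. The points of $C_x$ that occur include all those in $F$, and all lie in $F'':=U_4K_nF'$.

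Let $p_\xi$ be the law of $\xi$. Gibbs' inequality and (2) give
$$\mathrm H(Z\,|\,Q)\le\int\sum_{g\in C_x\cap F''}-\log p_\xi(\xi(gx))\,d\mu=\iota(C)\mathrm H(\xi)|F''|.$$
Both $|F'|/|F|$ and $|F''|/|F|$ tend to $1$, so (6) follows.

*Step 4: the entropy bound.* Let $\beta$ be a finite-valued observable of $X_\xi$, and let $\gamma>0$. Give the closed subsets of $G\times\mathbb N$ the Fell topology. By regularity, there are compact sets of configurations $\Lambda_i\subseteq\{\beta=i\}$ of total measure greater than $1-\gamma$.

There are $\delta>0$ and a compact $K$ such that no set $\delta$-approximates members of two different $\Lambda_i$ on $K$. Otherwise, letting $\delta\to0$ and $K\uparrow G$ would produce a common point of two of these compact sets.

Apply (6) to the window $KF$. For $p\in F$, the set $Z(x)p^{-1}$ $\delta$-approximates $\omega_\xi(px)$ on $K$. So $Z(x)$ determines $\beta(px)$ outside an event of probability $\gamma$. By Fano's inequality, whenever $P\subseteq F$ and $\#P\le L|F|$,
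$$\mathrm H(\beta^P)\le\mathrm H(Z)+L|F|\gamma',$$
where $\gamma'\to0$ as $\gamma\to0$. Let $F\to\infty$ and then $\gamma\to0$. $\square$

The next lemma adapts the construction of small free factors by Seward and Tucker-Drob [ST16].

**Lemma 3.2.** *For any cross-section $C$ and $\delta>0$, there is a labelling with $\mathrm H(\xi)<\delta$ such that $X_\xi$ is free.*

*Proof.* If $g\ne e$ fixes $\omega_\xi(x)$ and $ux\in C$, then $ux$ and $ugx$ are distinct points of $C$ with the same configuration. So it suffices to give different configurations to distinct points of $C$ in the same orbit.

Fix $j$, and call distinct $c,c'\in C$ adjacent if $c'\in U_jc$. This graph has degree at most some $\Delta$. We find a labelling $\xi_j$ of entropy less than $2^{-j}\delta$ that gives adjacent points different configurations. The join of the $\xi_j$, $j\ge1$, then has entropy less than $\delta$, so it is essentially countable-valued and has the required property.

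Let $C'\subset C$ have relative measure $1/m$. Cover $G$ by countably many Borel sets $\Omega$ such that $\Omega$ and $\Omega^{-1}$ have diameters smaller than the separation of $C$. Each $\Omega$ defines a partial injection $c\mapsto gc$ of $C$, where $g\in C_c\cap\Omega$.

Run through the pairs $(\Omega,i)$ with $1\le i\le m$. At each step, match $c$ to $(gc,i)\in C'\times\{1,\dots,m\}$ whenever both are still unmatched. At the end, no orbit has unmatched points on both sides. The two sides have equal measure, so by ergodicity the matching is complete almost everywhere.

We obtain $\tau:C\to G$ such that $c\mapsto\tau(c)c$ is an $m$-to-one map onto $C'$. By induction on the steps, $\tau(c)$ depends only on the configuration of $c$ for the labelling $1_{C'}$.

Join $\tau(c)c$ to $\tau(c')c'$ whenever these points differ and $c,c'$ are adjacent. This graph on $C'$ has degree at most $m\Delta$, so it has a proper Borel colouring with $m\Delta+1$ colours [KST99]. Let $\xi_j$ be the colour on $C'$ and $0$ elsewhere. Then $\mathrm H(\xi_j)=O((\log m)/m)$, which is small enough for large $m$.

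If adjacent $c,c'$ had the same configuration, then $\tau(c)=\tau(c')$. The distinct joined points $\tau(c)c$ and $\tau(c')c'$ would then have the same colour, a contradiction. $\square$

## 4 Bernoulli systems over a cross-section

**Proposition 4.1.** *Let $W$ be free and ergodic, with cross-section $D$ and automorphism $T$ as in Subsection 2.2. Let $B$ be a factor of $\Pi$ with $h(B)<\infty$. Then the lift of $T$ to $D\times B$ is isomorphic over $D$ to $T\times S$, where $S$ is a Bernoulli shift and $\iota(D)h(S)\le h(B)$.*

*Proof. Step 1: entropy.* For $z\in D$ let $Q_n(z):=\{\alpha_j(z):0\le j<n\}$. The relative entropy of the lift over $D$, multiplied by $\iota(D)$, equals
$$\sup_\beta\ \lim_{n\to\infty}\frac1n\int_D\mathrm H(\beta^{Q_n(z)})\,d\mu_D(z),\tag{7}$$
where $\beta$ runs over finite-valued observables of $B$.

By separation there is an $L$ such that, for $F$ far along a Følner sequence, each set $D_w\cap Fg$ has at most $L|F|$ points. Let $M_F$ be the inner supremum in (1) for this $\beta$ and $L$. Each element of $G$ lies in $Fg$ for a set of $g$ of measure $|F|$. So Shearer's inequality for fractional covers gives, with $Q=Q_n(z)$,
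$$\mathrm H(\beta^{Q})\le\frac1{|F|}\int_G\mathrm H(\beta^{Q\cap Fg})\,dg\le\frac{M_F}{|F|}\,|F^{-1}Q|.$$

By (2), $\int_D|F^{-1}Q_n(z)|\,d\mu_D$ is the expectation over $w\in W$ of the number of $z\in D$ for which $\{z,\dots,T^{n-1}z\}$ meets $Fw$. Divided by $n$, this number is at most $L|F|$ and tends to $0$ or $1$. Dominated convergence bounds the limit in (7) by $M_F/|F|$. Hence (7) is at most $h(B)$.

*Step 2: independence.* For $z\in D$, let $V(z)\subseteq G$ be the Voronoi cell of $e$ in the set $D_z$. Break ties among the nearest points $u$ to $g$ by a fixed Borel ordering of the elements $gu^{-1}$. The sets $V(T^jz)\alpha_j(z)$, $j\in\mathbb Z$, then partition $G$ into sets of positive measure.

The restrictions of $\Pi$ to these sets times $[0,\infty)$ are independent, have atomless laws, and determine $\Pi$. Identify the law of the restriction to $V(z)\times[0,\infty)$ with Lebesgue measure on $[0,1]$, measurably in $z$. This identifies the lift of $T$ to $D\times\Pi$ with the product of $T$ and the shift on $[0,1]^{\mathbb Z}$.

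The lift to $D\times B$ is an intermediate factor, and it has finite entropy by Step 1. Now apply (III). $\square$

## 5 Completed proof of Theorem A

*Step 1: a small free factor.* Apply Proposition 3.1 to $X$ with $\eta=\varepsilon/4$ to obtain $C$. Put $\iota:=\iota(C)$ and $\delta:=\varepsilon/(4\iota)$. By Lemma 3.2 there is $\xi_0$ with $\mathrm H(\xi_0)<\delta$ such that $W_0:=X_{\xi_0}$ is free.

The configurations with a point at $e$ form a cross-section $D$ of $W_0$, and its preimage is $C$. Choose $T$ on $D$ as in Subsection 2.2, and write $T$ also for its lifts.

*Step 2: a small Bernoulli system.* Apply Proposition 3.1 and Lemma 3.2 to $\Pi$. This gives a free factor $B_0$ of $\Pi$ with $h(B_0)<\iota\delta$. Proposition 4.1 associates to it a Bernoulli shift $S_0$ with $0<h(S_0)<\delta$.

*Step 3: splitting the cross-section.* Let $\mathcal F$ be the $\sigma$-algebra on $C$ generated by the factor maps to $Y$ and $W_0$. It is $T$-invariant because the $\alpha_j$ are $\mathcal F$-measurable. By (I), we obtain $\mathcal F'$ and a Bernoulli complement $S$.

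By Ornstein's theorem, $S\cong S'\times S_0^k$ for some $k\in\{0,1,\dots,\infty\}$ and some Bernoulli shift $S'$ with $h(S')<\delta$. Let $\mathcal F''$ be generated by $\mathcal F'$ and $S'$. Its relative entropy over $\mathcal F$ is less than $2\delta$. By (II), it is generated over $\mathcal F$ by the $T$-translates of a labelling $\xi_1$ with $\mathrm H(\xi_1)<2\delta$.

Let $W:=X_{(\xi_0,\xi_1)}$. This system extends $W_0$, so it is free. Proposition 3.1 gives
$$h(W)<\varepsilon/4+3\iota\delta=\varepsilon.$$

*Step 4: returning to $G$.* Let $C'$ be the preimage of $D$ in $Y\vee W$. The map $C\to C'$ generates exactly $\mathcal F''$, so
$$(C,T)\cong(C',T)\times S_0^k\quad\text{over }C'.$$

Put $B:=B_0^k$. This is Bernoulli, since dividing $[0,\infty)$ into sets of infinite measure yields countably many independent copies of $\Pi$. Apply the isomorphism of Proposition 4.1 in each of the $k$ coordinates, and pull it back along $C'\to D$. The lift of $T$ to $C'\times B$ is then also isomorphic over $C'$ to $(C',T)\times S_0^k$.

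Now (3) gives $X\cong(Y\vee W)\times B$ over $Y\vee W$. $\square$

# PART II. COUNTEREXAMPLES

## 6 An amenable group without the property

We prove Theorem B(1). The example is in the spirit of Meyerovitch's algebraic actions of positive entropy without homoclinic points [Me19].

In $\{\pm1\}^{\mathbb N}$ choose a closed nowhere dense set $E_0$ of uniform measure $t>0$. For each finite word whose cylinder meets $E_0$, add one point of that cylinder lying outside $E_0$. The added points accumulate only on $E_0$. So the resulting set $E$ is closed, and its isolated points are dense in it.

Let $M$ be the group of locally constant functions $E\to\mathbb F_3$, and let $K$ be its compact dual. The group $\Gamma=\bigoplus_{\mathbb N}\mathbb Z/2$ acts on $M$, with the $i$th generator multiplying by the $i$th coordinate. Products of coordinates span $M$, so invariant subgroups of $M$ are ideals.

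The group $G:=K\rtimes\Gamma$ is metabelian and unimodular. Let $\bar\Gamma=\prod_{\mathbb N}\mathbb Z/2$, and let $G$ act on $X:=K\times\bar\Gamma$, with Haar measure, by
$$(k,\gamma)(x,z)=(k+\gamma x,\ \gamma+z).$$
This action is free and ergodic.

*Positive entropy.* Normalize $|K|=1$. Let $\Gamma_n$ be generated by the first $n$ generators. The subgroups $K\rtimes\Gamma_n$ form a Følner sequence and have measure $2^n$. Put $\beta(x,z):=x(1_E)$. Then $\beta^{\Gamma_n}$ is equivalent to the restriction of $x$ to the functions of the first $n$ coordinates. These form a space of dimension at least $t2^n$, so $h(X)\ge t\log3$.

*No Bernoulli factors.* Let $B$ be any mixing factor of $X$. The $K$-invariant functions on $X$ are spanned by eigenfunctions of $\Gamma$, so $K$ acts ergodically on $B$. Its eigenspaces in $L^2(B)$ are therefore one-dimensional, and its eigenvalues form a $\Gamma$-invariant subgroup $I\le M$.

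If $I\ne0$, then the ideal $I$ contains the indicator of an isolated point of $E$. That indicator has a $\Gamma$-orbit of size at most two. The corresponding eigenspaces span a finite-dimensional $G$-invariant space orthogonal to the constants, which contradicts mixing. Hence $I=0$ and $B$ is trivial. $\square$

## 7 Non-amenable groups

Now let $G$ be countable and non-amenable. Call a $G$-system **Lebesgue** if its Koopman representation on mean-zero functions embeds in a multiple of the regular representation $\lambda$. Bernoulli shifts are Lebesgue. The class is closed under factors and, by Fell's absorption principle, under products. All its members are mixing.

### *7.1 A rigid code*

We use an expander code, as in [SS96]. By the Gilbert–Varshamov bound there is $\theta>0$ such that, for all large $d$, some subspace $L\le\mathbb F_2^d$ has codimension at most $d/8$ and minimum weight at least $\theta d$.

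By Kesten's criterion, the average of $\lambda$ over some finite symmetric set has norm less than $1$. Taking all words of a large fixed length in that set, we obtain such a $d$ and elements $s_1,\dots,s_d\in G$ with
$$\Big\|\frac1d\sum_i\lambda(s_i)\Big\|\le\theta/2.$$

Let $G$ act on $(\mathbb F_2^d)^G$ by $(ux)_{g,i}=x_{u^{-1}g,i}$, and define
$$X_0:=\big\{x:\ (x_{g,i})_{i}\in L\ \text{ and }\ (x_{gs_i^{-1},i})_{i}\in L\ \text{ for all }g\big\}.$$

**Proposition 7.1.** *Let $\mu$ be an invariant measure on $(\mathbb F_2^d)^G$ defining a Lebesgue system. Suppose this system splits as $Y\times B$, where $B$ is a factor of a Bernoulli shift and the coset $x+X_0$ is a function of the $Y$-coordinate. Then $B$ is trivial.*

The proof combines a spectral bound of the kind used in [LN11] with an interpolation argument familiar from [GS17, Bo22].

*Proof. Step 1: a gap.* Let $z$ be an equivariant map from a Lebesgue system to $X_0$. Consider the events
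$$E:=\{(z_{e,i})_i\ne0\},\qquad E':=\{(z_{s_i^{-1},i})_i\ne0\},$$
and let $m$ be the larger of their probabilities.

Put $w:=\frac1d\sum_i\mathbb P(z_{e,i}\ne0)$. Invariance and the minimum weight of $L$ give $w\ge\theta m$. On the other hand, $\{z_{e,i}\ne0\}\subseteq E\cap s_iE'$, so
$$w\le\frac1d\sum_i\mathbb P(E\cap s_iE')\le m^2+\theta m/2.$$
Therefore $m=0$ or $m\ge\theta/2$.

*Step 2: interpolation.* Write $x=\Phi(y,\psi(u))$, where $\Phi$ is the splitting, $u$ is i.i.d. and independent of $y$, and $\psi$ is the factor map onto $B$. Independently, take a copy $u'$ of $u$ and i.i.d. uniform variables $\tau_g\in[0,1]$. Let $u^t_g$ equal $u'_g$ if $\tau_g<t$, and $u_g$ otherwise.

The system $(y,u,u',\tau)$ is Lebesgue. By hypothesis,
$$z^t:=\Phi(y,\psi(u^t))-\Phi(y,\psi(u))$$
lies in $X_0$. Let $m(t)$ be the quantity from Step 1 for $z^t$.

A finite-valued function of $(y,u)$ can be approximated by functions that involve only finitely many coordinates of $u$. Hence $m(t)$ is continuous. Since $m(0)=0$, Step 1 forces $m(1)=0$. Thus $\psi(u)=\psi(u')$ almost surely, and $B$ is trivial. $\square$

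### *7.2 A subcode of positive entropy*

Now assume that $G$ is sofic. It remains to find a free Lebesgue measure on $X_0$ of positive entropy. We use Haar measure on a subgroup chosen by maximality. Related extremal choices of subgroups appear in Hayes' work [Ha].

A **sofic approximation** is a sequence $\sigma_n:G\to\mathrm{Sym}(V_n)$ with $\sigma_n(e)=\mathrm{id}$ that is asymptotically multiplicative and free. Finite products of sofic approximations, acting diagonally, are again sofic approximations.

Given $\sigma:G\to\mathrm{Sym}(V)$ and $x\in(\mathbb F_2^d)^V$, the **name** of $x$ at $v$ is $(x_{\sigma(g^{-1})v})_{g\in G}$. The **empirical measure** of $x$ is the law of its name at a uniformly random $v$. The sofic entropy of an invariant measure $\mu$ is the infimum, over neighbourhoods of $\mu$, of the upper exponential growth rate of the number of $x$ with empirical measure in that neighbourhood. It is a lower bound for Rokhlin entropy [Bo10].

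Let $M$ be the group of continuous linear forms on $(\mathbb F_2^d)^G$. For $\chi\in M$, let $\chi_v(x)$ be the value of $\chi$ on the name of $x$ at $v$. Along a sofic approximation, for each fixed $g$ and $\chi$,
$$(g\chi)_v=\chi_{\sigma_n(g^{-1})v}\quad\text{for all but }o(\#V_n)\text{ vertices }v.\tag{8}$$

For finite $J\subset M$ put
$$r_\sigma(J):=\frac{\dim\operatorname{span}\{\chi_v:\chi\in J,\ v\in V\}}{\#V}.$$
For any $N\subseteq M$, let $r(N)$ be the supremum of $\limsup_nr_{\sigma_n}(J)$ over all finite $J\subseteq N$ and *all* sofic approximations.

The conditions defining $X_0$ at $g=e$ are given by a set $N_0$ of at most $d/4$ forms, so $r(N_0)\le d/4$. By Zorn's lemma, choose a maximal set $N\supseteq N_0$ with $r(N)\le d/4$. Adjoining sums or translates does not change $r$, by linearity and (8). Hence $N$ is an invariant subgroup.

Let $X:=N^\perp\subseteq X_0$, with its Haar measure $\mu$.

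**Lemma 7.2.** *The system $X$ is Lebesgue and free.*

*Proof.* Suppose $\chi+N$ has infinite stabilizer, and choose $k$ distinct elements $g_1,\dots,g_k$ of it. Let $J\subset N$ be finite and contain every $g_j\chi-\chi$.

Classify the vertices $v$ by the value of $\chi_v$ modulo the span arising from $J$. By (8), all but $o(\#V_n)$ vertices lie in classes of size at least $k$. So adjoining $\chi$ increases $r_{\sigma_n}(J)$ by at most $1/k+o(1)$. Since $k$ is arbitrary and $J$ may be enlarged freely, $r(N\cup\{\chi\})\le d/4$. Thus $\chi\in N$.

Every nonzero element of $\widehat X=M/N$ therefore has finite stabilizer, and so $X$ is Lebesgue.

Suppose $g\ne e$ acts trivially on $X$. Then $N$ contains the forms $x\mapsto x_{g,i}-x_{e,i}$. The permutation $\sigma_n(g^{-1})$ has at most $(1/2+o(1))\#V_n$ cycles, so these forms would give $r(N)\ge d/2$. Hence the action is faithful.

For a mixing action of a countably infinite group, almost every stabilizer equals one fixed finite normal subgroup [TD15]. So $X$ is free. $\square$

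**Lemma 7.3.** *Along some sofic approximation, $X$ has sofic entropy at least $\frac34d\log2$.*

*Proof.* For finite $J\subset N$, let $\mathcal C(\sigma,J)$ be the common kernel of the forms $\chi_v$ with $\chi\in J$ and $v\in V$. Along every sofic approximation, its dimension is at least $(3d/4-o(1))\#V_n$.

Let $\chi\notin N$. By maximality there are a finite $J_\chi\subset N$, a number $c_\chi>0$, and a sofic approximation $\Sigma_\chi$ along which
$$r_{\sigma_n}(J_\chi\cup\{\chi\})>d/4+2c_\chi.$$
Take any finite $J$ with $J_\chi\subseteq J\subset N$. Eventually $r_{\sigma_n}(J)\le d/4+c_\chi$. Hence $\chi_v$ is nonzero on $\mathcal C(\sigma_n,J)$ for at least a proportion $c_\chi$ of the vertices.

Pulling a labelling back from one coordinate of a product of sofic approximations preserves its names. It therefore carries codewords to codewords. So, in a product containing $k$ copies of $\Sigma_\chi$, the form $\chi_v$ vanishes on the code for at most a proportion $(1-c_\chi)^k$ of the vertices, once $n$ is large.

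Apply this to longer and longer finite lists of $\chi\notin N$, and diagonalize. We obtain a sofic approximation $(\sigma_n)$ and finite sets $J_n\uparrow N$ such that the codes $\mathcal C_n:=\mathcal C(\sigma_n,J_n)$ satisfy:

- $\dim\mathcal C_n\ge(3d/4-o(1))\#V_n$;
- for each $\chi\notin N$, the form $\chi_v$ is nonzero on $\mathcal C_n$ for all but $o(\#V_n)$ vertices.

Let $x$ be uniform on $\mathcal C_n$. The average over $v$ of $\mathbb E(-1)^{\chi_v(x)}$ tends to $1_N(\chi)$, which is the Fourier coefficient of $\mu$ at $\chi$. So the expected empirical measure of $x$ converges to $\mu$.

Any limit law of the empirical measure is carried by invariant measures and has barycentre $\mu$. Since $\mu$ is ergodic, that law is the point mass at $\mu$. Thus most elements of $\mathcal C_n$ have empirical measure close to $\mu$, and the dimension bound finishes the proof. $\square$

*Proof of Theorem B(2).* By Lemmas 7.2 and 7.3, $X$ is free, is mixing, and has positive Rokhlin entropy. The coset $x+X_0$ is constant on $X$, so Proposition 7.1 applies to every splitting. $\square$

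*Remark.* Proposition 7.1 does not need soficity. Apply it to the uniform Bernoulli shift on $(\mathbb F_2^d)^G$. The factor $x+X_0$ has a generator of entropy at most $\frac d4\log2$, and no nontrivial Bernoulli factor splits off over it. So the *relative* weak Pinsker theorem fails for every non-amenable group over which this shift has Rokhlin entropy greater than $\frac d4\log 2$.

# PART III. MEASURES ON PRODUCT SPACES

## 8 Proof of Theorem C

Write $\mu_V:=\mu(\,\cdot\,|V)$. If $\xi$ has law $\nu$, its **dual total correlation** is
$$\mathrm{DTC}(\nu):=\mathrm H(\xi)-\sum_i\mathrm H(\xi_i\,|\,\xi_{-i})\ge0,$$
where $\xi_{-i}$ omits the $i$th coordinate.

The use of DTC, the discarding of coordinates, and the removal of one cell at a time are all from [Au18]. We replace Austin's decrement and sampling arguments by a single minimization. The local analysis of the minimizer resembles the convex-envelope treatment of hypercontractivity in [AGKN].

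### *8.1 Finding one concentrated set*

**Proposition 8.1.** *Let $r\in(0,1)$ and $c>(1-r)/r$. There are $\kappa,K>0$ such that every $\mu$ on every $A^n$ admits a set $V$ for which $\mu(V)\ge K^{-1}e^{-c\,\mathrm{TC}(\mu)}$ and $\mu_V$ satisfies $\mathrm T(\kappa n,r)$.*

*Proof.* Choose $0<a<r$, $0<\lambda'<\lambda<1$ and $\eta>0$ with
$$(1+\eta)^2(1-a)/(a\lambda')\le c.$$
Implied constants depend only on these parameters and $r$. By Pinsker's inequality every measure satisfies $\mathrm T(8r,r)$. So bounded $n$ can be handled by decreasing $\kappa$, and we may assume that $n$ is large.

*Step 1: discarding coordinates.* Let $h_k$ be the average entropy of the $k$-coordinate marginals of $\mu$. The increments $\Delta_k:=h_k-h_{k-1}$ are non-increasing. Put $s:=\lceil(1-a)n\rceil$. The average DTC of the $s$-coordinate marginals is
$$\sum_{k\le s}(\Delta_k-\Delta_s)\le(s-1)(\Delta_1-\Delta_s),$$
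while
$$\mathrm{TC}(\mu)=\sum_{k\le n}(\Delta_1-\Delta_k)\ge(n-s+1)(\Delta_1-\Delta_s).$$
So for some $S$ of size $s$, the marginal $\pi$ of $\mu$ on $A^S$ satisfies
$$\mathrm{DTC}(\pi)\le\tfrac{1-a}a\,\mathrm{TC}(\mu).$$
Give $A^S$ the metric in which each disagreement contributes $1/n$.

*Step 2: minimization.* Over nonempty $V\subseteq\operatorname{supp}\pi$ and probability measures $\nu$ on $V$, minimize
$$\Phi(V,\nu):=\mathrm{DTC}(\nu)+\lambda\,\mathrm D(\nu\|\pi_V)+\lambda'\log\frac1{\pi(V)}.$$
Fix a minimizer, and put $D:=\mathrm D(\nu\|\pi_V)$. Comparison with $(\operatorname{supp}\pi,\pi)$ gives
$$D+\log\frac1{\pi(V)}\le\mathrm{DTC}(\pi)/\lambda'.\tag{9}$$

For $\nu'\ll\nu$, let $\mathrm D_i(\nu'\|\nu)$ be the conditional divergence given all coordinates except $i$. Expanding each entropy about $\nu$ gives the exact identity
$$\Phi(V,\nu')-\Phi(V,\nu)=\ell(\nu'-\nu)-(1-\lambda)\mathrm D(\nu'\|\nu)+\sum_i\mathrm D_i(\nu'\|\nu),$$
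where $\ell$ is linear. The divergences vanish to second order at $\nu'=\nu$, so minimality forces $\ell(\nu'-\nu)=0$ for all such $\nu'$. A second use of minimality gives
$$(1-\lambda)\,\mathrm D(\nu'\|\nu)\le\sum_i\mathrm D_i(\nu'\|\nu).\tag{10}$$

Now apply Herbst's argument. Let $f$ be $1$-Lipschitz, let $t>0$, and take $\nu'\propto e^{tf}\nu$. Along a coordinate line $f$ has variance at most $1/(4n^2)$ under any measure, so $\mathrm D_i(\nu'\|\nu)\le t^2/(8n^2)$. The derivative of $t^{-1}\log\int e^{tf}d\nu$ is $\mathrm D(\nu'\|\nu)/t^2$. Integrating (10) therefore gives
$$\log\int e^{tf}d\nu\le t\int f\,d\nu+\frac{t^2}{8(1-\lambda)n}.$$
By Bobkov–Götze duality (see [Au18, §5.3]), every $\gamma$ satisfies
$$\bar d(\gamma,\nu)\le\sqrt{\frac{\mathrm D(\gamma\|\nu)}{2(1-\lambda)n}}.\tag{11}$$

*Step 3: level sets.* On $\operatorname{supp}\nu$ define $\zeta:=\lceil\log(d\nu/d\pi_V)\rceil$. For the values $j$ that occur, put
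$$V_j:=\{\zeta=j\},\qquad p_j:=\nu(V_j),\qquad q_j:=\pi_V(V_j),\qquad J:=\mathrm H(p).$$
The density of $\nu_{V_j}$ with respect to $\pi_{V_j}$ lies in $[e^{-1},e]$.

Since $u\log(1/u)\le1/e$, we have $\int|\zeta|\,d\nu\le D+2$. Comparison with a geometric distribution then gives
$$J\le\log(D+3)+2.\tag{12}$$

Data processing gives $\sum_jp_j\log(1/q_j)\le D+J$. Conditioning on $\zeta$ lowers each conditional entropy by at most $J$, so $\sum_jp_j\mathrm{DTC}(\nu_{V_j})\le\mathrm{DTC}(\nu)+nJ$. Inserting these bounds in $\Phi(V,\nu)\le\sum_jp_j\Phi(V_j,\nu_{V_j})$ yields
$$(\lambda-\lambda')D\le(n+1)J+1.$$
Together with (12), this shows that $J=O(\log n)$, *independently of $A$*.

By two applications of Markov's inequality, some $j$ satisfies both
$$\log(1/q_j)\le(1+\eta)(D+J)\quad\text{and}\quad\log(1/p_j)\le(1+\eta)J/\eta.$$
By (12), $J\le\eta D+O(1)$. So (9) and Step 1 give
$$\log\frac1{\pi(V_j)}\le c\,\mathrm{TC}(\mu)+O(1).$$

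*Step 4: concentration.* We have $\pi_{V_j}\le e^{R}\nu$ with $R=1+\log(1/p_j)=O(\log n)$. Apply (11) to both $\gamma$ and $\pi_{V_j}$. For any $\rho>0$ this gives
$$\bar d(\gamma,\pi_{V_j})\le\sqrt{\frac{\mathrm D(\gamma\|\pi_{V_j})}{2(1-\lambda)n}}+o(1)\le\frac{\mathrm D(\gamma\|\pi_{V_j})}{8(1-\lambda)\rho n}+\rho+o(1).$$
Take $\rho=(r-a)/2$.

Projection to $A^S$ does not increase divergence, and extending a coupling to the discarded coordinates costs at most $a$. So the preimage of $V_j$ in $A^n$ has the required properties, with $\kappa=4(1-\lambda)(r-a)$. $\square$

*Proof of the first assertion of Theorem C.* Remove cells one at a time. While the remaining set $W$ has $\mu(W)\ge\varepsilon$, [Au18, Corollary 3.2] gives
$$\mathrm{TC}(\mu_W)\le(\mathrm{TC}(\mu)+\log2)/\varepsilon.$$
Apply Proposition 8.1 to $\mu_W$ with exponent $c\varepsilon$. This yields a cell in $W$ that satisfies (c) and has $\mu$-measure at least $\varepsilon K^{-1}2^{-c}e^{-c\,\mathrm{TC}(\mu)}$. So the process ends within the number of steps allowed by (a), after enlarging $K$. Let $V_1$ be what remains. $\square$

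### *8.2 Optimality of the exponent*

Suppose that $c,\kappa,K$ work for mixtures. That is, every $\mu$ is a mixture of $m\le Ke^{c\,\mathrm{TC}(\mu)}$ measures, one of weight less than $\varepsilon$ and the others satisfying $\mathrm T(\kappa n,r)$.

Fix $r'\in(r,1)$ and $\varepsilon'\in(\varepsilon,1)$. Choose $\delta>0$ with
$$(1-2\delta)r'>r\quad\text{and}\quad(1-\varepsilon)(1-\delta)>1-\varepsilon'.$$
Take $n$ large, put $k:=\lfloor(1-r')n\rfloor$, and let $q\ge n$ be prime.

Over the alphabet $\mathbb F_q\cup\{*\}$, let $\mu$ give mass $1-\varepsilon'$ to the word $*\cdots*$. Let it spread the remaining mass uniformly over a Reed–Solomon code of length $n$ and dimension $k$. The support of $\mu$ is $r'$-separated, and
$$\mathrm{TC}(\mu)\le n\log2+\varepsilon'(n-k)\log q.$$

Let $\nu\ll\mu$ satisfy $\mathrm T(\kappa n,r)$. We claim that its atoms of mass less than $\delta$ have total mass less than $\delta$. Otherwise some set $V$ has $\delta\le\nu(V)<2\delta$, and then
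$$(1-2\delta)r'\le\bar d(\nu_V,\nu)\le r+\frac{\log(1/\delta)}{\kappa n},$$
which is false for large $n$.

The large atoms of the good terms in the mixture therefore form a set of at most $m/\delta$ points with $\mu$-measure at least $(1-\varepsilon)(1-\delta)$. This exceeds $1-\varepsilon'$, so the set contains a proportion of the $q^k$ codewords that is bounded below independently of $q$.

Letting $q\to\infty$ gives $k\le c\,\varepsilon'(n-k)$. Finally let $n\to\infty$, $r'\to r$ and $\varepsilon'\to\varepsilon$ to obtain $c\ge(1-r)/(\varepsilon r)$. $\square$

## 9 Some open questions

The results above leave three gaps.

1. Theorems A and B(1) do not determine exactly which unimodular amenable groups have the weak Pinsker property. In particular, Ornstein and Weiss' class of groups with a "good entropy theory" is wider than the class with zero self-entropy, and I do not settle that whole class.
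2. Theorem A assumes freeness. Austin's question about non-free actions is not treated here.
3. Does Theorem B(2) hold for every non-amenable group that has a free ergodic action of positive Rokhlin entropy? Soficity is used only in Subsection 7.2.
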